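\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Non-uniform hyperbolicity of the standard map driven by a slow Anosov map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard map with large parameter, coupled with a hyperbolic toral automorphism, is Bernoulli and non-uniformly hyperbolic as soon as the expansion of the automorphism exceeds an absolute constant. The automorphism may stay fixed while the parameter grows. The system then has no dominated splitting, and its top exponent obeys Chirikov's formula.
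\end{abstract}
\maketitle

\section{Introduction and Statement of the Results}

A conservative diffeomorphism is \emph{non-uniformly hyperbolic} (NUH) if its Lyapunov exponents are non-zero at Lebesgue almost every point. Pesin's theory \cite{Pe} describes such maps in great detail. Checking the property on a given map is difficult when there are no invariant cones, because a vector can lose later all the growth it has gained.

The test case is the standard family on $\T^2=\R^2/2\pi\Z^2$,
\[\mathbf s_r(x,y)=(2x-y+r\sin x,\;x),\]
for which Chirikov \cite{Ch} predicted an exponent close to $\log(r/2)$. Positivity of the metric entropy for all large $r$ was obtained recently in \cite{OA}, and Slijep\v cevi\'c \cite{Sl} showed that the exponent is of order $\log r$ outside a set of area $O(1/\log r)$. The elliptic islands found by Duarte \cite{Du} stand in the way of an almost everywhere statement.

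Such statements become possible when the map is forced. Let us recall the closest results.
\begin{itemize}
\item[$(i)$] Berger and Carrasco \cite{BC}, in the line of Viana's skew products \cite{Vi}, coupled $\mathbf s_N$ with the power $A^{2N}$ of a hyperbolic matrix. For $N$ large the resulting map is NUH, with exponents larger than $c\log N$ in modulus, and so are its conservative $\mathcal C^2$ perturbations. Carrasco \cite{Ca} extended the method to other skew products.
\item[$(ii)$] Obata \cite{Ob1} raised the bound to $(1-\delta)\log N$ and proved that this example is stably Bernoulli. The SRB measures of its perturbations are studied in \cite{Ob2} and by Carrasco, Obata, Saghin and Yang \cite{COSY}. The latter work and that of Cooper \cite{Co} place the example in a general theory of partially hyperbolic maps which expand on average.
\item[$(iii)$] Blumenthal, Xue and Young \cite{BXY} obtained exponents of order $\log r$ under very small independent noise with a density.
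\end{itemize}
See also the result of Baraviera on expanding forcing reported in \cite{Be}. In $(i)$ and $(ii)$ the base dominates the fiber, and in $(iii)$ the noise has infinite entropy. In each case the forcing supplies new information faster than the standard map uses it. In this work we remove that requirement.

Let $A\in SL_2(\Z)$ be hyperbolic with spectral radius $\mu$, and let $L\colon\T^2\to\T$ be a non-zero homomorphism. Consider the conservative diffeomorphism of $\T^2\times\T^2$
\[f(x,y,\theta)=f_{r,A,L}(x,y,\theta)=\big(\mathbf s_r(x,y)+(L\theta,0),\;A\theta\big).\]
Its exponents are $\pm\log\mu$ and two \emph{central exponents} $\pm\lambda$, $\lambda\ge0$, along the fibers $\T^2\times\{\theta\}$.

\begin{theorem}\label{main}
There are absolute constants $\mu_0$ and $r_0$ such that, for every $r\ge r_0$, every $A$ with $\mu\ge\mu_0$ and every $L\ne0$, the map $f$ is NUH and Bernoulli with respect to the Lebesgue measure. Moreover $\lambda/\log r\to1$ as $r\to\infty$, uniformly in $A$ and $L$.
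\end{theorem}

The example of \cite{BC} is a particular case, in which $\mu$ is exponentially large in $r$. By Theorem \ref{main}, the power $A^{2N}$ in that example can be replaced by $A^p$, with $p$ independent of $N$ and of $A$. When the base is slower than the fiber we can say more.

\begin{theorem}\label{slow}
For every $\delta>0$ there is $c>0$ such that, if $r$ is large enough and $\mu_0\le\mu\le r^{1-\delta}$, then:
\begin{enumerate}
\item $|\lambda-\log(r/2)|\le r^{-c}$;
\item $f$ has no dominated splitting;
\item $f$ is a $\mathcal C^2$ limit of smooth conservative diffeomorphisms whose exponents all vanish on a non-empty open set.
\end{enumerate}
\end{theorem}

Thus the assertion of \cite{BC} about the map itself needs no domination, whereas the assertion about its perturbations is false in this generality.

The proof rests on the following observation. Along an unstable line of $A$, the complex disc on which orbits stay together up to time $k$ must shrink like $\mu^{-k}$. Each time it shrinks by a large constant factor, the real orbits are spread around the fiber. For a slow base we can only guarantee this with frequency of order $1/\log r$. That is enough to end the stretches where growth is lost, and a multiscale induction then shows that these stretches are rare.

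The form of the induction comes from Anderson localization \cite{FS,DK}. The use of complex discs is in the spirit of Yomdin \cite{Yo}, and we also use the idea of mean porosity \cite{KR}. Lemma \ref{bridge} is a version for forced curves of the bridge estimate of \cite{OA,Sl}. No result of those two preprints is used.

\section{Preliminaries}

We fix $0<\delta\le10^{-4}$. The letters $C,c$ denote positive constants depending only on $\delta$. We suppose $r$ large in terms of $\delta$, and $o(1)$ tends to zero as $r\to\infty$, uniformly in everything but $\delta$. Put
\[\psi(x)=2x+r\sin x,\qquad M=r+3,\qquad B=\lceil\log^2r\rceil .\]

Since $A$ has no rational eigendirection, $\theta\mapsto(L\theta,LA^{-1}\theta)$ is a finite covering. It semiconjugates $f$ to
\[(x,y,z,w)\mapsto(\psi(x)-y+z,\;x,\;\tau z-w,\;z),\qquad\tau=\operatorname{tr}A.\]
The exponents are unchanged, so until Section \ref{S.erg} we assume that $f$ is this map. It is conjugate to its inverse by $(x,y,z,w)\mapsto(y,x,w,z)$. We write $f^j(m)=(x_{j+1},x_j,\theta_j)$ and $\theta_j=(\omega_{j+1},\omega_j)$, so that
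\begin{equation}\label{rec}
x_{j+1}+x_{j-1}=\psi(x_j)+\omega_j .
\end{equation}
Adding $te^u$ to $\theta_0$, where $e^u=(\mu,1)$, adds $\mu^jt$ to $\omega_j$. Here we took $\tau>0$. For $\tau<0$ the eigenvalue is $-\mu$, and only its modulus enters the estimates.

A \emph{Jacobi field} is a non-zero solution of $v_{j+1}+v_{j-1}=\psi'(x_j)v_j$. We write $V_j=(v_{j+1},v_j)$ and $V_j=P_{i,j}V_i$. The matrices $P_{i,j}\in SL_2(\R)$ form the central cocycle, and $\|P_{i,j}\|\le M^{|j-i|}$. The \emph{Dirichlet field} $U$ of $m$ is the one with $u_0=0$, $u_1=1$. The \emph{loss} of $V$ on $[i,j]$ is
\[\Delta_V(i,j)=j-i-\log_M\frac{|V_j|}{|V_i|}\in[0,2(j-i)].\]
It is additive over adjacent intervals.

\begin{lemma}\label{linear}
Let $0<\alpha\le1/10$, and let $r$ be large in terms of $\alpha$.
\begin{enumerate}
\item If $K\ge0$ and $\Delta_V(j,i)\le\alpha(i-j)+K$ for $j\le i\le n$, then $\|P_{j,n}\|\le4M^{2K+\alpha}|V_n|/|V_j|$.
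\item If $\Delta_V(0,n)$, $\Delta_U(0,n)$ and $\Delta_U(n,2n)$ are at most $n/10$, then $\Delta_V(n,2n)\le\Delta_U(n,2n)+1$.
\item Suppose $\Delta_U(0,j)\le\alpha j$ for $j\le n$. Let $\xi_{j+1}+\xi_{j-1}=\psi'(x_j)\xi_j+b_j$, with $|\xi_0|\le|\xi_1|$ and $|b_j|\le M^{(1-5\alpha)j}|\xi_1|$. Then $|(\xi_{n+1},\xi_n)|\ge\frac12M^{(1-\alpha)n}|\xi_1|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In orthonormal frames whose first vector is $V_i/|V_i|$, the matrix $P_{j,n}$ is triangular. Its diagonal entries are $(|V_n|/|V_j|)^{\pm1}$, and the third entry is at most
\[\sum_{i=j}^{n-1}\frac{|V_n|}{|V_{i+1}|}\,M\,\frac{|V_j|}{|V_i|}\le 2M^{2K+\alpha}\frac{|V_n|}{|V_j|}.\]

(2) As area is preserved, the sine of the angle between $U_n$ and $V_n$ is at most $M^{-1.8n}$. The claim follows from $\|P_{n,2n}\|\le M^n$ and $|U_{2n}|\ge|U_n|$.

(3) Part (1) with $K=\alpha j$ gives $\|P_{j,n}\|\le4M^{-(1-4\alpha)j}|U_n|$ for $j\ge1$. Now
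\[(\xi_{n+1},\xi_n)=\xi_1U_n-\xi_0P_{1,n}(1,0)+\sum_{j=1}^nb_jP_{j,n}(1,0),\]
and the terms after the first add up to at most $8|\xi_1||U_n|\sum_{j\ge1}M^{-\alpha j}$.
\end{proof}

We need the mixing of the base in a form which is uniform in $A$.

\begin{lemma}\label{mix}
Let $h_1,\dots,h_q\colon\T^2\to[0,1]$ be $\Lambda$-Lipschitz, and let $t_{i+1}-t_i\ge T\ge10$. Then
\[\int\prod_i h_i\circ A^{t_i}\le\prod_i\int h_i+Cq\Lambda\mu^{-T/8}.\]
\end{lemma}

\begin{proof}
Replace each $h_i$ by its Fej\'er mean of degree $d=[\mu^{T/4}]$, with uniform error $C\Lambda d^{-1/2}$. For a frequency $k\neq0$ with $|k|_\infty\le d$, the number $(k_1\mu+k_2)(k_1/\mu+k_2)$ is a non-zero integer. Hence $1/(2d)\le|k\cdot e^u|\le2\mu d$. In a sum $\sum_i\mu^{t_i}k^{(i)}\cdot e^u$ of such frequencies, the last non-zero term therefore exceeds all the others together. So the integral of the product of the Fej\'er means is the product of their integrals.
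\end{proof}

Let $D(s)$ be the closed complex disc of radius $s$ about $0$. We recall two classical facts.

\emph{Cartan's estimate} \cite[Lecture 11]{Le}. If $h$ is holomorphic on $D(3/4)$, $|h|\le1$ and $\max_{D(1/4)}|h|\ge e^{-d}$ with $d\ge1$, then $|\{t\in[-\frac14,\frac14]:|h(t)|<s\}|\le Cs^{c/d}$.

\emph{The covering principle.} Let $S\subset\R$ be bounded and measurable, and let $g\ge0$. If each $t\in S$ lies in the interior of an interval $I_t$ with $|S\cap I_t|\le\int_{I_t}g$, then $|S|\le2\int_{\bigcup I_t}g$.

\section{Families of Orbits}

\begin{definition}
A \emph{family} of size $R\le1$ is a solution $(x_j(t))_{j\ge0}$ of \eqref{rec}, holomorphic in $t$ and real for real $t$, with forcing $\omega_j+\beta_jt$. Either $\beta_j=\mu^j$ (\emph{unstable family}) or $\beta_j=0$ (\emph{fiber family}). We only consider real parameters $t$ such that $x_0,x_1$ are defined, and vary by at most $30$, on the closed disc of radius $R$ about $t$.
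\end{definition}

We denote by $m(t)$ the corresponding point of $\T^4$. For $k\ge1$, let $\rho_k=\rho_k(t)$ be the largest $\rho\le R$ such that
\[|x_j(t')-x_j(t)|\le30\quad\text{for all }0\le j\le k\text{ and all complex }t'\text{ with }|t'-t|\le\rho.\]
Let $D_k$ be this disc; note that $\rho_1=R$. The \emph{jump} at time $k\ge2$ is $J_k=\rho_{k-1}/\rho_k$. If $J_k>1$, then $\max_{D_k}|x_k-x_k(t)|=30$.

On $D_k$ we have
\begin{equation}\label{next}
x_{k+1}(t')=x_{k+1}(t)+\beta_k(t'-t)+O(M).
\end{equation}
By the Schwarz lemma it follows that
\begin{equation}\label{radii}
|x_j'(t)|\le\frac{30}{\rho_k}\quad(j\le k),\qquad c\min\Big(\frac{\rho_k}M,\frac1{\beta_k}\Big)\le\rho_{k+1}\le\frac{CM}{\beta_k}.
\end{equation}
In particular the jumps of a fiber family are at most $CM$.

We call $k$ a \emph{stretching time} for $t$ if $J_k\ge M^{3/4}$. In that case \eqref{next} and Cauchy's estimate on $D_{k-1}$ give $\rho_k^2|x_k''|\le CM^{-1/2}$ on $D_k$. Hence
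\begin{equation}\label{stretch}
\rho_kx_k'=\pm30+o(1),\qquad\rho_kx_{k-1}'=o(1)\qquad\text{on }D_k.
\end{equation}

Let $V(t)$ be a Jacobi field along the family, holomorphic in $t$ and real for real $t$. We measure its complexity by
\[\kappa_k(t)=\log\max_{D_k}|V_k|-\log\max_{D_{k+1}}|V_k|\ge0.\]
We have $|V_{k+1}|\le CM|V_k|$ on $D_{k+1}$, and $|V_{k+1}(t)|\ge|V_k(t)|/M$. So the sum telescopes:
\begin{equation}\label{kappa}
\sum_{1\le k<\ell}\kappa_k\le3\ell\log M+\log\frac{\max_{D_1}|V_1|}{|V_1(t)|}.
\end{equation}

The next lemma prevents the forcing from cancelling the non-linearity.

\begin{lemma}\label{sine}
Let $x$ be holomorphic on $D(1)$, with $x(0)$ real. If $|\sin x(t)-at-b|\le1/2$ on $D(1)$, then $|x-x(0)|<30$ on $D(1)$.
\end{lemma}

\begin{proof}
We have $|b|\le3/2$, so $|\sin x-1-at|\le3$. If $|a|>3$, Rouch\'e's theorem gives $\sin x-1$ exactly one zero, counted with multiplicity. This is impossible, because $\sin x-1=-2\sin^2(x/2-\pi/4)$. Thus $|a|\le3$, $|\sin x|\le5$ and $|\operatorname{Im}x|<3$.

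On each quarter of a radius, $\sin x$ varies by less than $2$. Since $\pm\sin x\ge1$ on the lines $\operatorname{Re}x\in\pm\pi/2+2\pi\Z$, the real part of $x$ varies there by less than $2\pi$. Finally $8\pi+3<30$.
\end{proof}

\begin{proposition}\label{spread}
There is a constant $J_*$ with the following property. Consider an unstable family with a Jacobi field $V$, and $t,k$ such that $J:=\min(J_k(t),M)\ge J_*$.
\begin{enumerate}
\item $J_{k+1}(t)\ge J^c$.
\item Suppose $\kappa_k(t)\le B^2$, and let $I=[t-\rho_k/4,t+\rho_k/4]$. For all $t'\in I$ outside a set of measure $(CJ^{-c}+o(1))|I|$, the time $k+1$ is stretching for $t'$,
\[\rho_k(t')\ge c|I|,\quad\rho_{k+1}(t')\le|I|,\quad|x'_{k+1}(t')|\ge r^{-\delta/2}\mu^k,\quad|\psi'(x_{k+1}(t'))|\ge r/B,\]
and $|v_{k+2}|\ge(r/B)|v_{k+1}|$ at every real parameter within $\rho_{k+1}(t')/r$ of $t'$.
\end{enumerate}
\end{proposition}

\begin{proof}
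Put $d=\log M/\log J\ge1$ and $\Lambda=r+\mu^k\rho_k$. Rescale the parameter so that $D_k=D(1)$.

On $D(J_k)$ we have $x_k(s)=x_k(0)+\beta s+G(s)$, with $G(0)=0$ and $|G|\le CM$. By the Schwarz lemma $|\beta|\le30+CM/J_k$, and so $|x_k-x_k(0)|\le CM$ on $D(J)$. By the three circles theorem, $|x_k-x_k(0)|\le C$ on $D(1+1/d)$.

Let $F$ be $x_{k+1}$ minus its Taylor polynomial of order one at $0$. By \eqref{rec}, $|F|\le Cr$ on $D(1+1/d)$. By Lemma \ref{sine} applied to $x_k$, we have $\max_{D(1)}|F|\ge r/2-90$. The three circles theorem now gives
\begin{equation}\label{lower}
\max_{D(s)}|F|\ge\tfrac r3\,s^{Cd}\qquad(0<s\le1).
\end{equation}
Since $|F|\le60$ on $D_{k+1}=D(1/J_{k+1})$, this proves (1). We take $J_*$ large enough that $D_{k+1}\subset D(1/4)$.

On $D(3/4)$ we have $x'_{k+1}=\Lambda+O(r)$. Together with \eqref{lower}, this shows that $\max_{D(1/4)}|x'_{k+1}|\ge\Lambda e^{-Cd}$. By Cartan's estimate, $|x'_{k+1}(t')|\ge\Lambda r^{-\delta/2}$ for $t'\in I$ outside a set of measure $CJ^{-c}$, which we discard. Cauchy's estimate gives $\rho_k(t')\ge c$, and \eqref{radii} gives $\rho_{k+1}(t')\le30r^{-1+\delta/2}$. Hence $k+1$ is a stretching time for $t'$.

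It remains to control $v_{k+2}/v_{k+1}=\psi'(x_{k+1})-z$, where $z=v_k/v_{k+1}$. Call \emph{levels} the points of $(r/B)\Z\cap[-3r,3r]$, and let $t_*$ maximize $|V_k|$ on $D_{k+1}$. The inequality $|v_k-\zeta v_{k+1}|(t_*)\ge|V_k(t_*)|/r$ holds for every level $\zeta$ except at most one, which we delete. By Jensen's formula, each remaining function $v_k-\zeta v_{k+1}$ has at most $C(\kappa_k+\log r)\le CB^2$ zeros in $D(1/2)$. Discard the $t'$ within $r^{-3/4}$ of one of these $CB^3$ zeros.

For a remaining $t'$, consider the interval of radius $\rho_{k+1}(t')$ about it. There $z$ stays in one component $Z$ of the complement of the levels in $\R\cup\{\infty\}$. Either $Z$ has length at most $2r/B$, or $|z|\ge2r$ on $Z$. By \eqref{stretch}, the proportion of this interval on which $\psi'(x_{k+1})$ is within $2r/B$ of $Z\cup\{0\}$ is at most $CB^{-1/2}$. By the covering principle, the remaining $t'$ at which this happens have measure $o(1)$. All the others satisfy (2), because $\psi'(x_{k+1})$ varies by $O(1)$ within distance $\rho_{k+1}(t')/r$ of $t'$.
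\end{proof}

\section{Central Exponents over a Fast Base}

\begin{proposition}\label{fast}
If $\mu\ge r^{1-\delta}$, then $\lambda\ge(1-30\delta)\log r$ almost everywhere.
\end{proposition}

\begin{proof}
Take an unstable family of size $1$ with $x_0,x_1$ constant, and let $V=U$. Put $y_k=\log_M(\mu^{k-1}\rho_k)$ and $y_k^-=\min(y_k,0)$. By \eqref{radii}, $y_k\le1.1$ and $y^-_{k+1}\ge y^-_k-2\delta$.

If the four jumps $J_{k+1},\dots,J_{k+4}$ are smaller than $M^{1/2}$, then $y$ increases by at least $0.4$ at each of these steps. Hence $y_{k+1}<0$ and $y^-_{k+1}\ge y^-_k+0.4$. As $y^-\le0$, such $k$ have upper density at most $5\delta$. For the other $k$, Proposition \ref{spread}(1) gives $J_{k+4}\ge M^c$. Using \eqref{kappa}, we conclude that for every $t$ the times $k$ with $J_k\ge M^c$ and $\kappa_k\le B^2$ have lower density at least $1-6\delta$.

Fix an interval $I_0$. The radii $\rho_k$ tend to zero uniformly. So for large $k$, Proposition \ref{spread}(2) and the covering principle show that the $t\in I_0$ for which $k$ is such a time, but $|u_{k+2}|<(r/B)|u_{k+1}|$, have measure $o(1)|I_0|$. Therefore $|U_{k+1}|\ge(r/B)|U_k|$ for an asymptotic proportion at least $1-14\delta$ of the pairs $(t,k)$. For all pairs, $|U_{k+1}|\ge|U_k|/M$.

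It follows that, on almost every unstable line, the mean of $\lambda$ over every interval is at least $(1-30\delta)\log r$. Lebesgue's differentiation theorem ends the proof.
\end{proof}

\section{Central Exponents over a Slow Base}

In this section and the next, $\mu_*(\delta)\le\mu\le r^{1-\delta}$, where $\mu_*(\delta)$ is a large constant. Then $\|Df^{\pm1}\|\le2M$, and by \eqref{radii} all jumps are at most $M^3$. Put $\ep=10^{-4}\delta$, $Q=M^{1-\ep/4}$ and
\[n_0=\lceil r^{\ep/100}\rceil,\quad n_{i+1}=n_i\lceil\sqrt{n_i}\,\rceil,\quad\ep_0=\ep/2,\quad\ep_{i+1}=\ep_i+n_i^{-1/5},\quad\sigma_i=M^{-10n_i}.\]
Observe that $\ep_in_i+1\le\ep n_i$ for every $i$. Define
\[\Delta_i(m)=\max\big(\Delta_U(0,n_i),\Delta_U(n_i,2n_i)\big),\qquad E_i=\{\Delta_i>\ep_in_i\}.\]
Let $\chi_i\colon\T^4\to[0,1]$ be $\sigma_i^{-1}$-Lipschitz, equal to $1$ within distance $2\sigma_i$ of $E_i$ and to $0$ beyond distance $3\sigma_i$. Let $g_i(\theta)$ be its mean on the fiber over $\theta$. A displacement of $3\sigma_i$ changes $U_j$, for $j\le2n_i$, by at most $M^{5n_i}\sigma_i$, whereas $|U_j|\ge M^{-2n_i}$. Hence $\chi_i$ vanishes outside $\{\Delta_i>\ep_in_i-1\}$.

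The main estimate is the following.

\begin{proposition}\label{msa}
For every $i\ge0$ we have $\Leb\{\Delta_i>\ep_in_i-1\}\le n_i^{-20}$. In particular $\Leb(E_i)\le\int g_i\le n_i^{-20}$.
\end{proposition}

If $|v_{j-1}|\le|v_j|$ and $|\psi'(x_j)|\ge Q$, then
\begin{equation}\label{cone}
|v_j|\le|v_{j+1}|\quad\text{and}\quad\Delta_V(j-1,j)\le\ep/3.
\end{equation}
The set $\{|\psi'|<2Q\}$ has measure at most $Cr^{-\ep/4}$, and $Cn_0r^{-\ep/4}\le n_0^{-20}$. This proves the case $i=0$. The induction step is done in the next section. We first draw the consequences.

\begin{definition}
A \emph{test of level $\nu$} is a pair of integers $(i,b)$ with $0\le i\le\nu$ and $Bn_i\le b\le\min(2Bn_{i+1},3Bn_\nu)$. A point $m$ is \emph{safe} at level $\nu$ if
\begin{enumerate}
\item $|\psi'(x_j)|\ge Q$ for $1\le j\le2Bn_0$;
\item $f^b(m)\notin E_i$ for every test $(i,b)$.
\end{enumerate}
It is \emph{strictly safe} if (1) holds with $2Q$ and $\dist(f^b(m),E_i)>\sigma_i$ for every test.
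\end{definition}

\begin{lemma}\label{safe}
Let $b_0\le3Bn_\nu$. Suppose that $m$ satisfies (1), and (2) for the tests with $b<b_0$. If $|v_0|\le|v_1|$, then $\Delta_V(0,j)\le2\ep j$ for all $j\le b_0$.
\end{lemma}

\begin{proof}
On $[0,2Bn_0]$ we use \eqref{cone}. Cut each $[2Bn_i,2Bn_{i+1}]$ into blocks of length $n_i$. We claim that a block $[j,j+n_i]$ with $j<b_0$ has loss at most $\ep n_i$. The interval $[j-n_i,j]$ is a union of earlier blocks or lies in $[0,2Bn_0]$, so by induction its loss is at most $\ep n_i$. As $(i,j-n_i)$ is a test, Lemma \ref{linear}(2) gives the claim. For $j$ inside a block of length $n_i$ we get $\Delta_V(0,j)\le\ep(j+n_i)\le2\ep j$.
\end{proof}

\begin{corollary}\label{chir}
$\lambda\ge(1-\ep)\log M$ almost everywhere, and $\int\lambda=\log(r/2)+O(r^{-c})$.
\end{corollary}

\begin{proof}
The first claim holds because $\Leb(E_i)\to0$. Let $W$ be the contracted Jacobi field given by Oseledets' theorem, so that $\int\lambda=\int\log(|W_0|_\infty/|W_1|_\infty)$.

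By Proposition \ref{msa}, outside a set of measure $1/n_0$ both $m$ and $f(m)$ are safe at every level. There Lemma \ref{safe} forces $|w_2|<|w_1|<|w_0|$, so the integrand equals
\[\log|\psi'(x_1)-w_2/w_1|=\log|\psi'(x_1)|+O(1/Q).\]
The integrand and $\log|\psi'(x_1)|$ both have $L^2$ norm $O(\log r)$, so the exceptional set contributes $O(n_0^{-1/2}\log r)$. Finally, the mean of $\log|2+r\cos x|$ is $\log(r/2)$.
\end{proof}

\section{Transitions}

We assume Proposition \ref{msa} for all $i\le\nu$, and put $n=n_\nu$, $N=n_{\nu+1}$. Tests and safety refer to level $\nu$. We show that an orbit rarely passes from growth to loss twice, and that it passes quickly from loss back to growth.

The first lemma compares length on a family with area on a fiber, after a stretch of nearly full growth.

\begin{lemma}\label{bridge}
Consider a family and integers $b\ge q\ge50n_i$. Let $S$ be a bounded measurable set of parameters at each of which:
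\begin{enumerate}
\item at most $q/10$ of the times in $(b-q,b]$ are not stretching;
\item $\|P_{b-q,b}\|\ge M^{0.98q}$;
\item $\beta_{b+1}\rho_{b-q+1}\le M^{-20q}$;
\item $\dist(f^b(m(t)),E_i)\le\sigma_i$.
\end{enumerate}
Then $|S|\le Cq\int_{\hat S}g_i(\theta_b(t))\,dt$, where $\hat S$ is the union of the intervals of center $t\in S$ and radius $\rho_{\lceil b-2q/3\rceil}(t)$.
\end{lemma}

\begin{proof}
Let $t\in S$. Choose a coordinate vector $e\in\R^2$ with $|P_{b-q,b}^{-1}e|\ge\frac12M^{0.98q}$. The points $f^b(m(t))+(se,0)$ define a fiber family of size $1$ for the reversed recurrence. Let $\hat\rho_j(t)$ be its radius at $s=0$ for the coordinates $x_j,\dots,x_{b+1}$.

The jumps of this family are at most $CM$, and $\hat\rho_{b-q}\le CM^{-0.98q}$. So at most $q/10$ of the $j\in[b-q,b)$ fail to be stretching for it. Hence there is $j\in[b-2q/3,b-q/3]$ such that $j+1$ is stretching for the given family and $j$ is stretching for the reversed one. The bound on the jumps also gives $\hat\rho_j\le M^{-q/4}$. At the cost of a factor $2q$, we may assume that $j$ and $e$ are constant on $S$.

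Fix $t_0\in S$, and let $I$ have center $t_0$ and radius $\rho_{j+1}(t_0)/30$. By \eqref{stretch}, $p(t)=(x_{j+1}(t),x_j(t))$ maps $I$ onto an almost horizontal arc $\Gamma$, with speed about $2/|I|$. We place $\Gamma$ in the fiber over $\theta_j(t_0)$. Let $\phi^s$ be the area preserving flow on this fiber which $f^{b-j}$ conjugates to the translation by $se$.

By (3), the forcing up to time $b+1$ varies by at most $M^{-20q}$ on $I$. For $t\in S\cap I$, the curve $s\mapsto\phi^sp(t)$ is therefore $M^{-10q}$-close in the $\mathcal C^1$ sense to the curve $(x_{j+1},x_j)$ of the reversed family of $t$. So for $|s|\le\hat\rho_j(t)$ it is almost vertical, with speed about $30/\hat\rho_j(t)$.

Consider the map $(t,s)\mapsto\phi^sp(t)$, for $t\in S\cap I$ and $|s|\le\hat\rho_j(t)/100$. It is injective. Indeed, suppose $\phi^sp(t)=\phi^{s'}p(t')$ with $\hat\rho_j(t')\le\hat\rho_j(t)$. Then $p(t')=\phi^{s-s'}p(t)$ lies on an almost vertical arc of length less than $1$ issued from $p(t)$, and this arc meets $\Gamma$ only once. The Jacobian of the map does not depend on $s$ and is at least $c/(|I|\hat\rho_j(t))$. Thus the image has area at least $c|S\cap I|/|I|$.

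By (4), $f^{b-j}$ sends this image within $\frac32\sigma_i$ of $E_i$. It remains within $2\sigma_i$ of $E_i$ when moved to the fiber over $\theta_b(t)$, for any $t\in I$. Hence $|S\cap I|\le C\int_Ig_i(\theta_b(t))\,dt$, and the covering principle applies.
\end{proof}

A multiple $T\in[0,2N]$ of $n$ is a \emph{bad time} for $m$ if $f^T(m)\in E_\nu$. From now on, a \emph{block} is an interval between consecutive multiples of $n$.

\begin{lemma}\label{two}
The points having two consecutive bad times at distance at least $Bn$ form a set of measure at most $n^{-35}$.
\end{lemma}

\begin{proof}
There are at most $Cn$ choices for the two times $T<T'$. Fix one. Take $T+n$ as the origin of time, and put $b=q=T'-T-n$. By Lemma \ref{linear}(2), applied block after block, $\Delta_U(0,q)\le\ep q$.

Consider the fiber families of size $1$ with $x_0$ constant and $x_1=t$. Their derivative is $U$, so $\rho_{j+1}\le CM^{-j+\ep q}$ for $j\le q$. As the jumps are at most $CM$, the hypotheses of Lemma \ref{bridge} hold with $i=\nu$. The intervals forming $\hat S$ have radius at most $M^{-q/4}$, so $\chi_\nu(f^{-n}m(t))=1$ on $\hat S$. Integrating over the families and using Lemma \ref{mix}, we bound the measure for this choice by
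\[CN\int g_\nu\circ A^T\cdot g_\nu\circ A^{T'}\le CN\big(n^{-40}+M^{10n}\mu^{-Bn/8}\big)\le n^{-38}.\qedhere\]
\end{proof}

We turn to the return to growth. Define on the base
\[\Phi=\sum_{\text{tests }(i,b)}b\;g_i\circ A^b.\]
By the induction hypothesis, $\int\Phi\le\sum_i(2Bn_{i+1})^2n_i^{-20}\le n_0^{-10}$. A parameter $t$ of an unstable family is \emph{launched at time $a$} if $a+1$ is a stretching time and $|x'_{a+1}(t)|\ge\mu^a$.

\begin{lemma}\label{run}
Let $I$ be an interval. The parameters $t\in I$ which are launched at time $a$, satisfy $\rho_{a+1}(t)\le|I|$, and for which $f^a(m(t))$ is not strictly safe, have measure at most
\[o(1)|I|+C\int_{3I}\Phi(\theta_a(t))\,dt.\]
\end{lemma}

\begin{proof}
If $t$ is launched at time $a$ and $|\psi'(x_{a+1})|\ge2Q$, then
\[|x'_{a+2}|\ge(2Q-1-\mu)|x'_{a+1}|\ge Q|x'_{a+1}|.\]
By \eqref{radii} and \eqref{stretch}, $t$ is then launched at time $a+1$. So at the first $j\ge1$ with $|\psi'(x_{a+j})|<2Q$, the time $a+j$ is stretching. By \eqref{stretch} and the covering principle, each $j\le2Bn_0$ accounts for a measure at most $Cr^{-\ep/4}|I|$. The total is $o(1)|I|$.

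For each other parameter under consideration, take a test $(i,b)$ violating strict safety, with $b$ minimal. By Lemma \ref{safe}, the Dirichlet field of $f^a(m(t))$ has loss at most $2\ep j$ on $[0,j]$, for $j\le b$. Apply Lemma \ref{linear}(3) with $\alpha=2\ep$ and $\xi_j=x'_{a+j}$. Together with \eqref{radii} and \eqref{stretch}, it gives
\[\rho_{a+j+1}\le CM^{-(1-2\ep)j}\rho_{a+1}\quad(j\le b),\qquad\mu^a\rho_{a+1}\le30.\]
By \eqref{radii} again, the jumps $J_{a+2},\dots,J_{a+b+1}$ are at most $CM$. Their product is at least $cM^{(1-2\ep)b}$, so at most $9\ep b$ of them are below $M^{3/4}$.

Let $q=\lceil100\ep b\rceil=\lceil\delta b/100\rceil$, which exceeds $50n_i$. Then
\[\mu^{a+b+1}\rho_{a+b-q+1}\le CM^{1-\delta b+2\ep b+q}\le M^{-20q}.\]
So Lemma \ref{bridge} applies with $a+b$ in place of $b$. We conclude by summing over the tests.
\end{proof}

Let $\Phi^*(\theta)$ be the supremum of the averages of $\Phi$ over the unstable segments centered at $\theta$. We call $\theta$ \emph{$\ell$-typical} if $\Phi^*(A^j\theta)>1/n_0$ for at most $\ell/B$ values of $j\in[1,\ell]$.

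\begin{lemma}\label{typical}
For $n^{5/4}\le\ell\le n^2$, the points which are not $\ell$-typical have measure at most $n^{-100}$.
\end{lemma}

\begin{proof}
The function $\Phi$ is $M^{4Bn}$-Lipschitz, and hence so is $\Phi^*$. By the maximal inequality, $\Leb\{\Phi^*\ge1/(2n_0)\}\le n_0^{-8}$. So the indicator of $\{\Phi^*>1/n_0\}$ is bounded by an $M^{5Bn}$-Lipschitz function with values in $[0,1]$ and integral at most $n_0^{-8}$.

Put $T=B^2n$ and $q=\lceil\ell/(BT)\rceil$. A non-typical orbit visits this set at $q$ times which are congruent modulo $T$. These times can be chosen in at most $T(6B)^q$ ways. By Lemma \ref{mix} the measure is at most $T(6B)^q(n_0^{-8q}+e^{-n})$. This is enough, since $n^{1/5}\le q\le n/B^2$.
\end{proof}

\begin{proposition}\label{recover}
Let $n^{5/4}\le\ell\le n^2$ and $R=M^{-\ell/B}$. Consider an unstable family of size $R$ and a Jacobi field, defined on $D(4R)$ and satisfying there
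\[|x_0-x_0(0)|\le1,\quad|x_1-x_1(0)|\le1,\quad v_1=1,\quad|v_0|\le M^\ell.\]
Let $F$ be the set of $t\in[-R,R]$ such that $\theta_0(t)$ is $\ell$-typical, and there is no $a\in[1,\ell]$ with $f^a(m(t))$ safe and $|v_a|\le|v_{a+1}|$. Then $|F|\le n^{-100}R$.
\end{proposition}

\begin{proof}
Let $t\in F$. By \eqref{radii}, $J_2\cdots J_{\ell-1}\ge R\mu^{\ell-2}/(CM)\ge\mu^{3\ell/4}$. Each jump is at most $M^3$. Hence $J_k\ge\mu^{1/4}$ for at least $\ell\log\mu/(6\log M)\ge\ell/\log M$ times $k<\ell$. By \eqref{kappa}, at most $\ell/B$ times have $\kappa_k>B^2$. At most $\ell/B$ have $\Phi^*(\theta_{k+1}(t))>1/n_0$. After removing these, at least $\ell/B$ times remain.

Let $k$ be one of them. Put $a=k+1$, $I=[t-\rho_k/4,t+\rho_k/4]$ and $\gamma=M^{-B^2n}$. We claim that
\begin{equation}\label{hole}
\text{at least half of $I$ lies at distance at least $\gamma|I|$ from $F$.}
\end{equation}
If $\mu_*(\delta)$ is large, nine tenths of the $t'\in I$ satisfy the conclusions of Proposition \ref{spread}(2). For them
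\[|x'_{k+2}|\ge\big(r/B-1-\mu r^{\delta/2}\big)|x'_{k+1}|\ge\frac r{2B}|x'_{k+1}|\ge\mu^{k+1},\]
so they are launched at time $a$. As $\Phi^*(\theta_a(t))\le1/n_0$, Lemma \ref{run} shows that those $t'$ for which, in addition, $f^a(m(t'))$ is strictly safe fill at least half of $I$.

Let $t''$ be within $\gamma|I|$ of such a $t'$. We have $\rho_{a+1}(t')\ge cM^{-6}|I|$. So $|v_a|\le|v_{a+1}|$ at $t''$, by Proposition \ref{spread}(2), and $f^a(m(t''))$ is within $M^9\gamma$ of $f^a(m(t'))$. During the next $3Bn$ iterates this distance stays below $\sigma_\nu$. Hence $f^a(m(t''))$ is safe and $t''\notin F$, which proves \eqref{hole}.

Each such $I$ lies in an interval of length at most $6|I|$ from the dyadic grid or from its translate by $1/3$. Put $p=B^3n$, so that $2^{-p}<\gamma/10$. Call a grid interval \emph{porous} if at least $1/12$ of its $2^p$ descendants of generation $p$ miss $F$. The radius $\rho_k$ is at least halved at each remaining time. So by \eqref{hole}, each $t\in F$ lies in a chain of at least $n^{1/5}$ porous intervals of one grid, contained in $[-4R,4R]$, whose generations differ by at least $p$.

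Inside a grid interval, the points of $F$ lying in such a chain of length $j$ have relative measure at most $(11/12)^j$. This follows by induction on $j$: take the maximal porous intervals, and apply the case $j-1$ in those of their descendants of generation $p$ which meet $F$. Thus $|F|\le CR(11/12)^{n^{1/5}}$.
\end{proof}

To use this proposition at a late time, we need families along which the past of the orbit barely moves. Let $H_T$ be the tridiagonal matrix with diagonal $\psi'(x_1),\dots,\psi'(x_{T-1})$ and off-diagonal entries $-1$. By Cramer's rule,
\begin{equation}\label{green}
\det H_T=u_T,\qquad H_T^{-1}(i,j)=u_iw_j/u_T\quad(i\le j),
\end{equation}
where $w_j$ is the value at $T$ of the Jacobi field with $V_j=(1,0)$. We call $a$ a \emph{restart time} of $m$ if $f^a(m)$ is safe and $|u_a|\le|u_{a+1}|$.

\begin{corollary}\label{restart}
Let $n^{5/4}\le\ell\le n^2$, $1\le T\le n^2$ and $K=M^{\ell/(10B)}$. The points with $\|H_T^{-1}\|\le K$ and no restart time in $[T,T+\ell)$ have measure at most $Cn^{-100}$. For $T=1$ the condition on $H_T$ is void.
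\end{corollary}

\begin{proof}
On $\{u_T\ne0\}$ the functions $(x_0,x_T,\theta_{T-1})$ are local coordinates, in which the Lebesgue measure has density $1/|u_T|$. Let $\phi^t$ be the local flow which fixes $x_0$ and $x_T$ and adds $te^u$ to $\theta_{T-1}$. Put $R=K^{-10}$.

Suppose $\|H_T^{-1}\|\le K$ at $m$, and let $t\in D(4R)$. The displacement $y$ of $(x_1,\dots,x_{T-1})$ must solve
\[-H_Ty=(\mu^{j-T+1}t)_j+O(r|y|^2).\]
The contraction principle gives a solution with $|y|\le K^{-8}$, holomorphic in $t$. Along it $H_T$ changes by at most $K^{-7}$. So $\|H_T^{-1}\|\le2K$ there, and $u_T$ changes by a factor at most $2$. By \eqref{green}, $|u_{T-1}/u_T|\le2K$. Hence Proposition \ref{recover} applies to the family $f^{T-1}\phi^t(m)$ with the field $U/u_T$.

Let $S$ be the set of points of the statement for which $\theta_{T-1}$ is $\ell$-typical. For $|t|\le R/2$ we have $\Leb(\phi^tS)\ge\frac12\Leb(S)$. By Proposition \ref{recover}, a given point belongs to $\phi^tS$ for a set of such $t$ of measure at most $n^{-100}R$. Fubini's theorem gives $\Leb(S)\le2n^{-100}$, and Lemma \ref{typical} accounts for the other points.
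\end{proof}

\begin{proof}[Proof of Proposition \ref{msa}]
Let $\ell=\lceil n^{5/4}\rceil$. By Lemma \ref{two} and Corollary \ref{restart}, every $m$ outside a set of measure $2n^{-35}\le N^{-20}$ has the following properties.
\begin{itemize}
\item[(A)] Consecutive bad times are less than $Bn$ apart.
\item[(B)] For $0\le T\le2N$, the point $f^T(m)$ has a restart time in $[1,\ell]$.
\item[(C)] If $T\le3N$ and $\|H_T^{-1}\|\le M^{40\ell}$, then $m$ has a restart time in $[T,T+B^2\ell)$.
\end{itemize}
We show that such a point satisfies $\Delta_{\nu+1}(m)\le\ep_{\nu+1}N-1$.

By Lemma \ref{safe}, for every restart time $a$ some block in $[a,a+3Bn]$ has $U$-loss at most $n/10$. By Lemma \ref{linear}(2), the following blocks have loss at most $\ep_\nu n+1$ until a bad time is met. By (B) this control begins before time $2\ell$.

Suppose there is a bad time, and let $T_1$ be the first one. By (B), $f^a(m)$ is safe for some $a\in(T_1,T_1+\ell]$, so $[a+Bn,a+3Bn]$ contains no bad time. By (A), all the bad times are then smaller than $T_2=T_1+2\ell$. Up to time $T_2$ the uncontrolled blocks have total length at most $4\ell+O(n)$. Therefore
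\[\Delta_U(i,j)\le(j-i)/10+10\ell\qquad(0\le i\le j\le T_2).\]
Choose $T\in\{T_2,T_2+1\}$ with $|u_T|\ge|U_{T_2}|/2$. In \eqref{green} we have $|u_i|\le M^{10\ell}|U_j|$, and Lemma \ref{linear}(1) gives
\[|w_j|\le\|P_{j,T_2}\|\le4M^{20\ell+1}|U_{T_2}|/|U_j|.\]
Thus $\|H_T^{-1}\|\le M^{40\ell}$. By (C) the control resumes before time $T_2+2B^2\ell$, and it lasts until $2N$.

In every case, the blocks of $[0,2N]$ with loss larger than $\ep_\nu n+1$ have total length at most $3B^2\ell$. Hence
\[\Delta_{\nu+1}(m)\le\ep_\nu N+N/n+6B^2\ell\le(\ep_\nu+n^{-1/5})N-1.\qedhere\]
\end{proof}

\section{Ergodicity}\label{S.erg}

We return to general $A$ and $L$. We use the following facts from Pesin theory \cite{Pe,BP}, valid for a smooth conservative NUH diffeomorphism. Its ergodic components have positive measure, and it is Bernoulli if all its powers are ergodic. Moreover there is a full measure set of points, which we call \emph{generic}, such that two of them lie in the same component whenever the unstable manifold of one meets the stable manifold of the other transversally. This last fact is Hopf's argument. As in \cite{Ob1}, large exponents will give large invariant manifolds.

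\begin{proposition}\label{erg}
If $r$ is large and $\lambda\ge0.99\log M$ almost everywhere, then $f$ is Bernoulli.
\end{proposition}

\begin{proof}
A \emph{horizontal arc} at $m=(x,y,\theta)$ is the graph through $m$, in its fiber, of a function on $[x-10,x+10]$ whose derivative is $1$-Lipschitz and bounded by $1/10$. Let $G_T$ be the set of points having a horizontal arc whose $j$-th preimage has length at most $CM^{-3j/4}$ for all $j\le T$. Put $G^u=\bigcap_TG_T$. By the Arzel\`a--Ascoli theorem, the unstable manifold of a point of $G^u$ contains a horizontal arc.

Through almost every point passes a linear fiber family whose derivative grows at rate $\lambda$. Then $\liminf\frac1k\log(1/\rho_k)\ge0.99\log M$, and the jumps are at most $CM$. By the Pliss lemma, the times $k$ such that $\rho_{k-j}/\rho_k\ge M^{3j/4}$ for all $j<k$ have lower density at least $0.9$. By \eqref{stretch} and Cauchy's estimate, $f^{k-1}(m)\in G_T$ at every such time $k>T$. Hence $G^u$ has relative measure at least $0.9$ in each ergodic component of $f$. Reversing time, we obtain a set $G^s$ with the same property, whose points have a vertical arc in their stable manifold.

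Let $X,Y$ be ergodic components of a power $f^p$. Averaging over $i$, we find $i$ such that $G^u$ has relative measure at least $0.8$ in $f^iX$, and $G^s$ has relative measure at least $0.8$ in $f^iY$. Since $A^p$ is ergodic, almost all fibers of $f^iX$ have the same area. So $f^iX\cap G^u$ has positive area in the fibers over a set of measure at least $0.8$, and the same is true of $f^iY\cap G^s$. Some fiber therefore contains generic points $m\in f^iX\cap G^u$ and $m'\in f^iY\cap G^s$. Their arcs cross transversally in that fiber.

Consider the tangent plane of $W^u(m)$ at the crossing point. Its projection to the base lies in the unstable line of $A$. This projection is not zero, because backward iteration contracts area on the plane and preserves area on the fibers. The symmetric statement holds for $W^s(m')$. So the two planes span $\R^4$, and $X=Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and of Theorem \ref{slow}(1)]
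Put $\delta_0=10^{-4}$ and $\mu_0=\mu_*(\delta_0)$. Proposition \ref{fast} and Corollary \ref{chir}, with $\delta=\delta_0$, give $\lambda\ge0.99\log M$ almost everywhere for every $\mu\ge\mu_0$. So $f$ is NUH and Bernoulli, and $\lambda$ is constant.

Now let $\delta\le\delta_0$ and $\mu_0\le\mu\le r^{1-\delta}$. If $\mu\le r^{1-\delta_0}$, we apply Corollary \ref{chir} with $\delta_0$. Otherwise $\mu\ge\mu_*(\delta)$ for large $r$, and we apply it with $\delta$. This proves Theorem \ref{slow}(1). Together with Proposition \ref{fast} it gives $(1-30\delta)\log r\le\lambda\le\log M$ for all $\mu\ge\mu_0$, once $r$ is large in terms of $\delta$.
\end{proof}

\section{Absence of Domination and of Robustness}

\begin{proof}[Proof of Theorem \ref{slow}(2)]
Since $\lambda>\log\mu$, the two extreme Oseledets directions are tangent to the fibers. So both bundles of a dominated splitting $E\oplus F$ would meet the fiber direction almost everywhere, and by continuity everywhere. On the invariant fiber $\theta=0$ this gives a dominated splitting for the area preserving map $\mathbf s_r$, which would then be Anosov. But $\mathbf s_r$ acts unipotently on homology, whereas an Anosov map of a torus acts hyperbolically \cite{Ma}.
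\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}(3)]
The origin $O$ is fixed by $f$. Its eigenvalues have moduli $\sigma>\mu>1/\mu>1/\sigma$, and the extreme ones belong to the fiber. By \cite[Theorem C]{Du}, for a dense set of large parameters the saddle $(0,0)$ of $\mathbf s_r$ has a quadratic homoclinic tangency which unfolds generically. So we may assume that there is one, at a point $p$ of the fiber $\theta=0$.

The unfolding gives parameters $r_j\to r$ and periodic points $p_j\to p$, of periods $N_j\to\infty$, which follow the homoclinic orbit once. Their orbits meet a fixed ball around $p$ only at $p_j$, and the distance from the $i$-th iterate to $O$ is exponentially small in $\min(i,N_j-i)$. Let $P_j\in SL_4(\R)$ be the derivative of the return map at $p_j$.

Let $F_1\subset F_2\subset F_3$ and $G_1\subset G_2\subset G_3$ be the flags at $p$ of the directions most contracted in the past and in the future, respectively. The tangency means that $F_1=G_1$. We write linear maps from a basis $(e_i)$ with $F_l=\langle e_1,\dots,e_l\rangle$ to a basis $(e'_i)$ with $G_{4-l}=\langle e'_{l+1},\dots,e'_4\rangle$. The identity then has first column $(0,0,0,*)$. Let $d_l(g)$ be the leading principal minor of order $l$ of $g$.

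For $l=1,2,3$, the operator $\Lambda^lD_Of_{r_j}$ has a simple dominant eigenvalue $a_{l,j}$, of modulus at least $r/2$. Along the orbit of $p_j$ the cocycle is a uniformly summable perturbation of this constant one. So $a_{l,j}^{-N_j}\Lambda^lP_j$ converges to an operator of rank one, with image $\Lambda^lF_l$ and kernel $\{\xi:\xi\wedge\Lambda^{4-l}G_{4-l}=0\}$. Consequently, as polynomials in $g$,
\[a_{l,j}^{-N_j}\operatorname{tr}\Lambda^l(gP_j)\longrightarrow c_l\,d_l(g),\qquad c_l\ne0.\]

Choose $g_0\in SL_4(\R)$ near the identity, with the same first column, such that the minors with rows $1,\dots,l-1$ and columns $2,\dots,l$ are non-zero for $l=2,3$. Then $(d_1,d_2,d_3)$ vanishes at $g_0$ and is a submersion there. To see this, vary the first three entries of the first column, and adjust the fourth to keep the determinant. Hence for large $j$ there is $g$ near $g_0$ such that $gP_j$ has eigenvalues $e^{\pm i\alpha},e^{\pm i\beta}$, with $\alpha,\beta,\pi$ rationally independent. We compose $f_{r_j}$ with a conservative diffeomorphism, $\mathcal C^2$-close to the identity and supported in the ball, which fixes $p_j$ with derivative $g$.

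There is no resonance of order two. So in a volume preserving chart the new return map is $Z\circ(gP_j)$, with $Z(z)=z+O(|z|^3)$. The isotopy $Z(sz)/s$ is generated by divergence free fields of order $|z|^3$, which have primitive $2$-forms of order $|z|^4$. Cutting these forms off at radius $\eta$ gives a conservative diffeomorphism equal to $Z$ near $0$ and $O(\eta)$-close to the identity in the $\mathcal C^2$ topology. After composition with its inverse, the return map is linear and elliptic near $p_j$. All the exponents vanish on a neighborhood of this point.
\end{proof}

\section{Concluding Remarks}

The lower bound $\mu\ge\mu_0$ is essential to our argument at one place: Proposition \ref{recover} needs jumps large enough for Proposition \ref{spread}. We have not computed $\mu_0$, and we do not know whether Theorem \ref{main} holds for the finitely many remaining values of the trace.

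The linearity of the coupling enters through \eqref{next} and Lemma \ref{sine}. Weak non-linear couplings are not covered.

Robustness fails for $\mu\le r^{1-\delta}$ by Theorem \ref{slow}, and holds for the exponentially fast bases of \cite{BC}. Our method uses analyticity and does not locate the transition between the two behaviors.

Finally, Pesin's formula and Theorem \ref{slow} show that for a fixed base with $\mu\ge\mu_0$ the metric entropy of $f$ is $\log\mu+\log(r/2)+O(r^{-c})$. Almost all of it is produced by the standard map, and a forcing of bounded entropy is enough to remove every island.

\begin{thebibliography}{COSY}
\bibitem[BP]{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.
\bibitem[Be]{Be} M. Benedicks, \emph{Non uniformly hyperbolic dynamics: H\'enon maps and related dynamical systems}, Proceedings of the ICM (Beijing, 2002), arXiv:math/0304450.
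\bibitem[BC]{BC} P. Berger and P. D. Carrasco, \emph{Non-uniformly hyperbolic diffeomorphisms derived from the standard map}, Comm. Math. Phys. 329 (2014).
\bibitem[BXY]{BXY} A. Blumenthal, J. Xue and L.-S. Young, \emph{Lyapunov exponents for random perturbations of some area-preserving maps including the standard map}, Ann. of Math. 185 (2017).
\bibitem[Ca]{Ca} P. D. Carrasco, \emph{Random products of standard maps}, Comm. Math. Phys. 377 (2020).
\bibitem[COSY]{COSY} P. D. Carrasco, D. Obata, R. Saghin and J. Yang, \emph{Expanding on average diffeomorphisms}, arXiv:2610.25559.
\bibitem[Ch]{Ch} B. V. Chirikov, \emph{A universal instability of many-dimensional oscillator systems}, Phys. Rep. 52 (1979).
\bibitem[Co]{Co} B. Cooper, \emph{Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center}, arXiv:2610.24946.
\bibitem[DK]{DK} H. von Dreifus and A. Klein, \emph{A new proof of localization in the Anderson tight binding model}, Comm. Math. Phys. 124 (1989).
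\bibitem[Du]{Du} P. Duarte, \emph{Plenty of elliptic islands for the standard family of area preserving maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 11 (1994), 359--409.
\bibitem[FS]{FS} J. Fr\"ohlich and T. Spencer, \emph{Absence of diffusion in the Anderson tight binding model for large disorder or low energy}, Comm. Math. Phys. 88 (1983).
\bibitem[KR]{KR} P. Koskela and S. Rohde, \emph{Hausdorff dimension and mean porosity}, Math. Ann. 309 (1997).
\bibitem[Le]{Le} B. Ya. Levin, \emph{Lectures on entire functions}, American Mathematical Society, 1996.
\bibitem[Ma]{Ma} A. Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. 96 (1974).
\bibitem[Ob1]{Ob1} D. Obata, \emph{On the stable ergodicity of Berger--Carrasco's example}, Ergodic Theory Dynam. Systems 40 (2020).
\bibitem[Ob2]{Ob2} D. Obata, \emph{Open sets of partially hyperbolic skew products having a unique SRB measure}, arXiv:2107.12916.
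\bibitem[OA]{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, github.com/openai/math.
\bibitem[Pe]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem[Sl]{Sl} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.
\bibitem[Vi]{Vi} M. Viana, \emph{Multidimensional nonhyperbolic attractors}, Publ. Math. IH\'ES 85 (1997).
\bibitem[Yo]{Yo} Y. Yomdin, \emph{Local complexity growth for iterations of real analytic mappings and semicontinuity moduli of the entropy}, Ergodic Theory Dynam. Systems 11 (1991).
\end{thebibliography}
\end{document}
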